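\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{IntroTheo}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\lr}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}

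\begin{document}

\title{Non-abelian finiteness in higher class field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the finiteness theorem of Wiesend's higher class field theory from characters to representations of arbitrary rank. On a regular scheme which is flat and of finite type over $\Z$, every compatible system of Artin representations on curves comes from an Artin representation of the fundamental group. No bound on the images, the coefficient fields or the ramification is assumed. For odd $\ell$ we show that a compatible system of $\Ql$-representations comes from a lisse sheaf if and only if the non-abelian composition factors of its monodromy groups on vertical curves have bounded order.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Let $X$ be a regular arithmetic scheme, by which we mean a connected regular separated scheme, flat and of finite type over $\Z$. A semisimple representation of $\pi_1(X)$ is determined by its Frobenius eigenvalues at the closed points of $X$. The existence problem of higher class field theory asks which collections of eigenvalues occur. A necessary condition is that on the normalization of each curve in $X$ they be the Frobenius eigenvalues of some representation. We call a collection with this property a \emph{compatible system}.

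For characters of finite order the condition is also sufficient. This is one way to state the main result of Wiesend's class field theory \cite{W1,W2}, as completed by Kerz and Schmidt \cite{KeSch} and by Kerz \cite{Kerz}. Nothing uniform is asked of the infinitely many characters on curves. That their orders are bounded is part of the conclusion, and is known as Wiesend's finiteness theorem, see \cite[Theorem 5.1]{KeSch} and \cite[Section 8]{Kerz}.

The existence theorems known in higher rank take such a bound as a hypothesis. Wiesend's theorem on covering data \cite[Theorem 3.5]{KeSch} needs Galois groups of bounded order unless they are abelian. Drinfeld's theorem on $\ell$-adic sheaves \cite[Theorem 2.5]{Dr} needs one finite extension of $\Q_\ell$ which contains the coefficients on all curves, and so does its refinement by Shimizu \cite{Shi}. For a variety over a finite field and a system with bounded ramification, a common coefficient field exists by work of Deligne \cite{Del,EK}. His argument takes place in a single characteristic and does not compare the fibres of $X$ over different primes.

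Our main result is the following. A curve is called vertical if it has positive characteristic.

\begin{IntroTheo}
Let $X$ be a regular arithmetic scheme.
\begin{enumerate}
\item[\rm (i)] Every compatible system of Artin representations of rank $r$ on $X$ comes from a continuous representation $\pi_1(X)\to \GL_r(\CC)$, which is unique up to isomorphism.
\item[\rm (ii)] A covering datum on $X$ is effective if and only if its Galois groups on vertical curves have abelian normal subgroups of bounded index.
\item[\rm (iii)] Let $\ell$ be a prime invertible on $X$, and assume $\ell\neq 2$ or $r\le 2$. A compatible system of $\Ql$-representations of rank $r$ on $X$ comes from a lisse $\Ql$-sheaf if and only if the non-abelian composition factors of its monodromy groups on vertical curves have bounded order.
\end{enumerate}
\end{IntroTheo}

Part (i) solves the existence problem for Artin representations completely. Part (iii) falls short of a complete $\ell$-adic solution: we do not know whether its condition holds automatically. It shows that the only possible obstruction consists of larger and larger finite simple groups of Lie type in the residual monodromy. In particular there is no obstruction for coefficients in an infinite extension of $\Q_\ell$ with finite residue field, such as $\Q_\ell(\mu_{\ell^\infty})$.

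The frame of the proof is Wiesend's. One fibres $X$ into curves over a base $W$, bounds the monodromy on the fibres over a Chebotarev set in $W$, and transports the bound along a horizontal curve. In the abelian case the transport is a density count. This count fails already for dihedral groups, where half of the elements have order two however large the group is. Instead we force the horizontal curve through well-chosen points of a section. Its monodromy then becomes independent of any prescribed covering of $W$ (Section~3). This requires no information about the monodromy of horizontal curves, and it yields one explicit bound for all primes at once (Section~4). For (iii) we apply that bound to the residual representations, and then control the coefficient fields by means of de Jong's conjecture, proved by de Jong and Gaitsgory in the cases listed (Section~5). The theorem is deduced in Section~6. In Section~7 we recover the abelian finiteness theorem and show that flatness over $\Z$ is needed.

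A reader interested only in (i) and (ii) can omit Sections~1.4, 1.5 and~5.

\section{Background Material}

\subsection{Algebraic Geometry}

\subsubsection*{General definitions}
We write $|X|$ for the set of closed points of a scheme $X$ of finite type over $\Z$, and $\kk(x)$ for the residue field at $x$. For connected $X$ the Frobenius $\Frob_x\in\pi_1(X)$ is defined up to conjugation. A curve on $X$ is an integral closed subscheme $C$ of dimension one, and $\tilde C$ denotes its normalization.

\begin{defi}
A \emph{test curve} is a connected regular one-dimensional scheme $C$ of finite type over $\Z$ together with a morphism $C\to X$. It is \emph{horizontal} if it is flat over $\Z$ and \emph{vertical} otherwise. It \emph{passes through} $x\in|X|$ if some point of $C$ over $x$ has residue field $\kk(x)$.
\end{defi}

We use Bloch's approximation lemma in the following form \cite[Theorem 2.15(i)]{Dr}.

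\begin{prop}\label{Approx}
Let $X$ be a regular arithmetic scheme, $S\subset |X|$ a finite set and $G$ a finite quotient of $\pi_1(X)$. Then there is a horizontal test curve $C$ through all points of $S$ such that $\pi_1(C)\to G$ is surjective.
\end{prop}

The curve of loc.~cit.\ is automatically horizontal once we have added to $S$ two points of different characteristics.

\subsubsection*{Elementary fibrations}
By an \emph{elementary fibration} we mean a morphism $X\to W$ of regular arithmetic schemes with a section $s:W\to X$, such that $X$ is the complement of finitely many disjoint sections in a smooth projective relative curve over $W$ with geometrically connected fibres. This notion is stable under base change along an \'etale morphism $W'\to W$ of regular arithmetic schemes. The next statement is a consequence of Artin's theorem, see \cite[Lemma 1.1]{KeSch}.

\begin{prop}\label{ElFib}
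If $X$ is a regular arithmetic scheme with $\dim(X)>1$, there are an \'etale morphism $X'\to X$ and an elementary fibration $X'\to W$.
\end{prop}

\subsubsection*{Fundamental group}
Let $X\to W$ be an elementary fibration. For $w\in |W|$ let $P_w$ be the geometric fundamental group of the fibre $X_w$, based at the section, and set $F_w=\Frob_{s(w)}$. Then
\[
\pi_1(X_w)=P_w\rtimes F_w^{\hat\Z}\; .
\]
The following is \cite[XIII 2.12, 4.3, 4.4]{SGA1}.

\begin{prop}\label{Homotopy}
Let $L$ be a set of primes invertible on $W$. There are a topologically finitely generated pro-$L$ group $\Pi$, a continuous action of $\pi_1(W)$ on $\Pi$, and a surjection
\[
\pi_1(X)\lr \Pi\rtimes\pi_1(W)
\]
with the following property. For each $w\in|W|$, and a suitable choice of paths, the induced map on $\pi_1(X_w)$ identifies $\Pi$ with the maximal pro-$L$ quotient of $P_w$ and sends $F_w$ to $(1,\Frob_w)$.
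\end{prop}

\subsection{Chebotarev density}\mbox{}\\
We need two standard consequences of the density theorem \cite[Theorem 7]{Serre}.

\begin{prop}\label{Cheb}
Let $Y$ be a connected normal scheme of positive dimension and of finite type over $\Z$, and let $G$ be a finite quotient of $\pi_1(Y)$. Every element of $G$ is conjugate to $\Frob_y$ for some $y\in|Y|$. If $Y$ is flat over $\Z$, then $y$ can be chosen such that $\kk(y)$ is a prime field.
\end{prop}

\subsection{Finite groups}\mbox{}\\
A finite group is not the union of the conjugates of a proper subgroup. In other words:

\begin{lem}\label{GroupGen}
A subgroup of a finite group which meets all conjugacy classes is the whole group.
\end{lem}

Call a finite group \emph{$J$-Jordan} if it has an abelian normal subgroup of index at most $J$. This property passes to subgroups.

\begin{prop}\label{Jordan}
Let $r$ and $b$ be positive integers.
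\begin{enumerate}
\item[\rm (i)] There is a $J$ such that every finite subgroup of $\GL_r(\CC)$ is $J$-Jordan.
\item[\rm (ii)] There is a $J$ such that a finite subgroup of $\GL_r(\Fl)$ is $J$-Jordan whenever it acts semisimply and its non-abelian composition factors have order at most $b$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is Jordan's theorem. Let $G$ be as in (ii). By Larsen and Pink \cite[Theorem 0.2]{LP} it has normal subgroups $G_3\subset G_2\subset G_1$ such that $[G:G_1]$ is bounded in terms of $r$, the group $G_1/G_2$ is a direct product of simple groups of Lie type, $G_2/G_3$ is abelian, and $G_3$ is an $\ell$-group. The group $G_3$ acts both semisimply and unipotently, so it is trivial. It remains to bound the number of simple factors of $G_1/G_2$.

Let $q\neq \ell$ be a prime. A Sylow $q$-subgroup of $G_1$ is monomial. It therefore has a diagonal subgroup of index at most $r!$ and can be generated by $r+r!$ elements. It surjects onto a product of Sylow $q$-subgroups of the simple factors, so at most $r+r!$ factors have order divisible by $q$. The order of each factor is divisible by some prime $q\neq\ell$ with $q\le b$. Hence there are at most $b(r+r!)$ factors.
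\end{proof}

\subsection{Deformation rings}\label{SecDef}\mbox{}\\
Let $\Pi$ be a topologically finitely generated pro-$\ell$ group. Let $R$ be the universal deformation ring of the trivial $r$-dimensional determinant of $\Pi$ over $\F_\ell$, in the sense of Chenevier. We recall what we need from \cite[Sections 1, 2 and 3.1]{Che}.

The ring $R$ is a complete noetherian local $\Z_\ell$-algebra with maximal ideal $\m$ and residue field $\F_\ell$. Each $g\in \Pi$ has a universal characteristic polynomial in $R[T]$. It depends continuously on $g$, and the coefficients of these polynomials generate $R$ topologically. If $\mathcal O$ is the ring of integers of a finite extension of $\Q_\ell$, the characteristic polynomials of a continuous representation $\Pi\to\GL_r(\mathcal O)$ are the images of the universal ones under a continuous homomorphism $R\to\mathcal O$. Conversely, a homomorphism from $R$ to an algebraically closed field gives a semisimple representation of the abstract group $\Pi$ with the corresponding characteristic polynomials, unique up to isomorphism.

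Automorphisms of $\Pi$ act on $R$. For each $k$ the universal determinant modulo $\m^k$ factors through a finite characteristic quotient of $\Pi$. So a continuous action of a profinite group on $\Pi$ induces a continuous action on each of the finite rings $R/\m^k$.

\subsection{De Jong's conjecture}\mbox{}\\
The following theorem is due to de Jong \cite{dJ} for $n\le 2$ and to Gaitsgory \cite{Gai} for $\ell\neq2$.

\begin{theo}\label{deJong}
Let $Y$ be a smooth geometrically connected curve over a finite field of characteristic different from $\ell$, and let $K$ be a local field of characteristic $\ell$. Assume $\ell\neq 2$ or $n\le 2$. Then every continuous representation $\pi_1(Y)\to\GL_n(K)$ has finite image on the geometric fundamental group.
\end{theo}

\section{Compatible systems and order functions}

\noindent Let $X$ be a regular arithmetic scheme, and let $\Lambda$ be $\CC$ or $\Ql$. In the second case we assume that $\ell$ is invertible on $X$. Representations of profinite groups over $\Lambda$ are continuous. Thus they have finite image if $\Lambda=\CC$, and they are defined over a finite extension of $\Q_\ell$ if $\Lambda=\Ql$.

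Suppose that $f$ assigns to each $x\in|X|$ an unordered $r$-tuple $f(x)$ of elements of $\Lambda^\times$, which we call its eigenvalues. Let $Y\to X$ be of finite type and let $y\in|Y|$ lie over $x$. We define $f(y)$ by raising the entries of $f(x)$ to the power $[\kk(y):\kk(x)]$.

\begin{defi}
We call $f$ a \emph{compatible $\Lambda$-system} of rank $r$ if for every test curve $C$ there is a semisimple representation $\rho_C:\pi_1(C)\to\GL_r(\Lambda)$ such that $\rho_C(\Frob_y)$ has eigenvalues $f(y)$ for all $y\in |C|$. The image of $\rho_C$ is the \emph{monodromy group} of $f$ on $C$.
\end{defi}

By Proposition~\ref{Cheb} each $\rho_C$ is unique up to isomorphism.

For the finiteness theorem we keep track only of the orders of Frobenius elements. Given a map $N:|X|\to\Z_{>0}$ and a point $y$ over $x$ as above, set
\[
N(y)=\frac{N(x)}{\gcd\bigl(N(x),[\kk(y):\kk(x)]\bigr)}\; .
\]
This is the rule by which the order of a group element changes when it is raised to the power $[\kk(y):\kk(x)]$. In particular it is transitive.

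\begin{defi}
Let $e$ and $J$ be positive integers. We call $N$ an \emph{order function of defect $e$} if for every test curve $C$ there is a finite quotient $G_C$ of $\pi_1(C)$ in which
\[
\ord(\Frob_y^{\,e})=N(y)\qquad\text{for all } y\in|C|\; .
\]
We say that $N$ is \emph{$J$-Jordan} if $G_C$ can be chosen $J$-Jordan for all vertical $C$.
\end{defi}

Both notions are stable under pullback along morphisms of regular arithmetic schemes.

\begin{rem}\label{Closed}
It is enough to verify either definition on the normalizations of the curves on $X$. Indeed, a test curve either factors through such a normalization or maps to a closed point $x$. In the first case we restrict the given homomorphism. In the second case we pull back a diagonal representation, respectively the cyclic quotient of order $N(x)$, from $\pi_1(x)=\hat\Z$. The diagonal representation exists because $x$ lies on some curve, so that its eigenvalues are roots of unity if $\Lambda=\CC$ and units if $\Lambda=\Ql$.
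\end{rem}

\begin{example}\label{ExCov}
A \emph{covering datum} \cite[Section 3]{KeSch} consists of an open normal subgroup of $\pi_1(\tilde C)$ for each curve $C$ on $X$ and an open subgroup of $\pi_1(x)$ for each $x\in |X|$. Whenever $y\in|\tilde C|$ lies over $x$, the two are required to have the same preimage in $\pi_1(y)$. The datum is \emph{effective} if all these subgroups are the preimages of one open normal subgroup of $\pi_1(X)$. Its \emph{Galois groups} are the given quotients of the groups $\pi_1(\tilde C)$.

The index $N(x)$ of the subgroup at $x$ is an order function of defect $1$. It is $J$-Jordan if the Galois groups on vertical curves are.
\end{example}

\begin{example}\label{ExRes}
Let $f$ be a compatible $\Ql$-system of rank $r$. Let $N(x)$ be the least common multiple of the orders in $\Fl^\times$ of the reductions of the eigenvalues at $x$. Let $G_C\subset\GL_r(\Fl)$ be the image of the semisimplified reduction of $\rho_C$. The order of a unipotent element of $\GL_r(\Fl)$ divides $\ell^r$, and the order of a semisimple element is prime to $\ell$. So $N$ is an order function of defect $\ell^r$.

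Eigenvalues do not see unipotent parts, so the compatibility of $f$ does not directly provide a covering datum. This is why we allow a defect.
\end{example}

\section{The independence lemma}

\noindent The next lemma says that, up to the defect, every value of an order function recurs over any prescribed Chebotarev class of the base. It makes no assumption on the groups $G_C$.

\begin{lem}[Independence]\label{Indep}
Let $X\to W$ be an elementary fibration. Let $N$ be an order function of defect $e$ on $X$ with $N(s(w))=1$ for all $w\in |W|$. Let $U\subset W$ be a dense open subscheme, $\Gamma$ a finite quotient of $\pi_1(U)$ and $\gamma\in\Gamma$. Then for every $x\in|X|$ there are $w\in|U|$ and $y\in |X_w|$ such that
\begin{enumerate}
\item[\rm (i)] $\Frob_w$ is conjugate to $\gamma^e$ in $\Gamma$,
\item[\rm (ii)] $N(x)$ divides $e\,N(y)$.
\end{enumerate}
\end{lem}

Note that $x$ need not lie over $U$.

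\begin{proof}
Choose $u_1,\ldots,u_k\in|U|$ whose Frobenius elements represent all conjugacy classes of $\Gamma$. By Proposition~\ref{Approx} there is a horizontal test curve $C$ through $x$ and $s(u_1),\ldots,s(u_k)$. Let $C_U\subset C$ be the preimage of $U$, and let $\Theta$ be the image of
\[
\pi_1(C_U)\lr G_C\times\Gamma\; .
\]
The projection $\Theta\to G_C$ is surjective since $C_U$ is a dense open subscheme of the normal scheme $C$.\\[2mm]
{\bf Claim.} $(1,\delta^e)\in\Theta$ for every $\delta\in\Gamma$.

\begin{proof}
Consider a point of $C$ over $s(u_i)$ with residue field $\kk(u_i)$. Its Frobenius is an element $(h_i,\delta_i)$ of $\Theta$ with $\delta_i$ conjugate to $\Frob_{u_i}$. We have $h_i^e=1$ because $N(s(u_i))=1$. By Lemma~\ref{GroupGen} the projection $\Theta\to\Gamma$ is surjective. Hence one of the $(h_i,\delta_i)$ is conjugate inside $\Theta$ to an element $(h,\delta)$, and the $e$-th power of this element is $(1,\delta^e)$.
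\end{proof}

Let $g\in G_C$ be the Frobenius of a point over $x$ with residue field $\kk(x)$. Then $N(x)=\ord(g^e)$. Choose $\delta$ with $(g,\delta)\in \Theta$. The claim gives
\[
(g^e,\gamma^e)=(g,\delta)^e\cdot(1,\delta^e)^{-1}\cdot(1,\gamma^e)\in\Theta\; .
\]
By Proposition~\ref{Cheb} this element is conjugate to the Frobenius of a point $z\in|C_U|$ whose residue field is a prime field. Let $y$ and $w$ be the images of $z$ in $X$ and $W$. All three points have the same residue field. So (i) holds, and $N(y)=\ord(g^{e^2})$, which gives (ii).
\end{proof}

\section{Finiteness}

\noindent We can now prove the non-abelian form of Wiesend's finiteness theorem. We state it as an effaceability result, since this is what the induction requires.

\begin{theo}[Finiteness]\label{Finiteness}
Let $N$ be a $J$-Jordan order function of defect $e$ on a regular arithmetic scheme $X$. Then there are a regular arithmetic scheme $X'$ and an \'etale morphism $X'\to X$ such that $N(x')=1$ for all $x'\in|X'|$.
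\end{theo}

\begin{proof}
We argue by induction on $\dim(X)$. If $\dim(X)=1$, then $X$ is itself a test curve and we take the covering with group $G_X$.

Let $\dim(X)>1$. By Proposition~\ref{ElFib} we may assume that there is an elementary fibration $X\to W$. We apply the induction hypothesis to the pullback of $N$ along $s$ and make the resulting base change. So we may assume that $N(s(w))=1$ for all $w\in|W|$. We may also assume that $m=J!$ is invertible on $W$.

For $w\in|W|$ write $G_w$ for the group $G_{X_w}$, and choose an abelian normal subgroup $A_w\subset G_w$ of index at most $J$. Let $P'_w\subset P_w$ be the intersection of all open normal subgroups of index at most $J$. Proposition~\ref{Homotopy}, applied to the set of primes $\le J$, shows that $P'_w$ is an open characteristic subgroup whose index $d$ does not depend on $w$.

For a prime $q$ different from the characteristic of $\kk(w)$ let $M_q(w)$ be the maximal abelian pro-$q$ quotient of $P'_w$. The open subgroup $P'_w\rtimes F_w^{\hat\Z}$ of $\pi_1(X_w)$ defines a smooth geometrically connected curve over $\kk(w)$. Let $\mathcal J_w$ be its generalized Jacobian, formed with respect to the reduced boundary. Then $M_q(w)$, with its action of $F_w$, is the $q$-adic Tate module of $\mathcal J_w$. If $\kk(w)_a$ denotes the extension of degree $a$, we therefore have
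\begin{equation}\label{Jac}
M_q(w)/(F_w^a-1)M_q(w)\;\cong\;\mathcal J_w(\kk(w)_a)\otimes\Z_q\; ,
\end{equation}
and this group is finite. We write $v_q$ for the $q$-adic valuation.\\[2mm]
{\bf Claim 1.} $v_q(\#G_w)\le v_q(ed)+v_q\bigl(\#\,M_q(w)/(F_w^m-1)M_q(w)\bigr)$.

\begin{proof}
The kernel of $P_w\to G_w/A_w$ has index at most $J$, so the image $H$ of $P'_w$ in $G_w$ lies in $A_w$. The image of $F_w^m$ lies in $A_w$ as well, so it centralizes $H$. Thus the $q$-primary part of the abelian group $H$ is a quotient of $M_q(w)/(F_w^m-1)M_q(w)$. Finally $F_w^e$ is trivial in $G_w$ because $N(s(w))=1$. Therefore $[G_w:H]$ divides $ed$.
\end{proof}

Fix two points $w_1,w_2\in|W|$ of different characteristics and set
\[
n_i=\#\mathcal J_{w_i}(\kk(w_i)_{em})\; ,\qquad B=e^2\,d\,n_1n_2\; .
\]
{\bf Claim 2.} $N(x)$ divides $B$ for every $x\in|X|$.

\begin{proof}
Let $q$ be any prime. Put $U=W[1/q]$ and choose $i$ with $w_i\in U$. Apply Proposition~\ref{Homotopy} over $U$, with $L$ consisting of $q$ and the primes $\le J$. The quotient of $P_w$ by the kernel of $P'_w\to M_q(w)$ is a pro-$L$ group. We thus obtain a finitely generated $\Z_q$-module $M$ with a continuous action of $\pi_1(U)$ such that
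\[
(M_q(w),F_w)\cong(M,\Frob_w)\qquad\text{for all } w\in|U|\; .
\]
Let $\gamma=\Frob_{w_i}$ and $k=v_q(n_i)$. By \eqref{Jac} the submodule $(\gamma^{em}-1)M$ has index $q^k$, so it contains $q^kM$. Let $\Gamma$ be the image of $\pi_1(U)$ in $\Aut(M/q^{k+1}M)$.

Lemma~\ref{Indep} provides $w\in|U|$ and $y\in|X_w|$ such that $N(x)$ divides $eN(y)$ and such that some representative $\varphi$ of $\Frob_w$ acts on $M/q^{k+1}M$ as $\gamma^e$. Then
\[
(\varphi^m-1)M+q^{k+1}M=(\gamma^{em}-1)M\supset q^kM\; .
\]
By Nakayama's lemma $q^k$ kills $M/(\varphi^m-1)M$. Hence $(\varphi^m-1)M=(\gamma^{em}-1)M$. Now Claim~1 gives $v_q(\#G_w)\le v_q(ed\,n_i)$. Since $N(y)$ is the order of an element of $G_w$, we get $v_q(N(x))\le v_q(e^2d\,n_i)\le v_q(B)$.
\end{proof}

By Claim~2 and Proposition~\ref{Cheb} the exponent of every $G_w$ divides $eB$. Shrink $W$ so that $eB$ becomes invertible, and apply Proposition~\ref{Homotopy} to the set $L$ of prime divisors of $emB$. Then each map $P_w\to G_w$ factors through $\Pi$.

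Let $\Pi'\subset \Pi$ be the intersection of the open normal subgroups of index at most $J$. Let $\Pi''\subset\Pi'$ be the closed subgroup generated by the commutators and the $eB$-th powers. This is an open characteristic subgroup of $\Pi$. It maps trivially to every $G_w$, because $\Pi'$ maps into $A_w$.

Let $X'\to X$ be the connected \'etale covering defined by the subgroup $\Pi''\rtimes\pi_1(W)$ of $\Pi\rtimes\pi_1(W)$. For $w\in|W|$ the fibre $X'_w$ is connected, and the image of $\pi_1(X'_w)$ in $G_w$ is generated by $F_w$. This image is killed by $e$. So $N(x')=1$ for all closed points $x'$ of $X'_w$, and the theorem follows.
\end{proof}

\section{Coefficient fields}

\noindent In this section $\ell$ is invertible on all schemes, and we assume that $\ell\neq2$ or $r\le2$. Theorem~\ref{Finiteness} will take care of the reduction of an $\ell$-adic system. It remains to show that the coefficient fields cannot grow once the reduction is trivial.

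\subsection{Fixed points on deformation spaces}\mbox{}\\
Let $X\to W$ be an elementary fibration. Let $\Pi$ be the group of Proposition~\ref{Homotopy} for $L=\{\ell\}$, and let $R$ be the ring of Section~\ref{SecDef}. For $\delta\in\pi_1(W)$ let $I_\delta\subset R$ be the ideal generated by the elements $\delta(a)-a$ with $a\in R$.

The first lemma is a variant for determinants of an argument of de Jong \cite{dJ}, which was also used by Drinfeld \cite{DrK}.

\begin{lem}\label{Artinian}
If $\gamma$ is a positive power of the Frobenius at a point $w_0\in|W|$, then the ring $R/(I_\gamma+\ell R)$ is finite.
\end{lem}

\begin{proof}
Otherwise this ring has a quotient which is a domain of dimension one. Passing to the normalization we get a continuous homomorphism $\theta:R\to\F[[t]]$ with infinite image which kills $I_\gamma$. Here $\F$ is a finite field of characteristic $\ell$. Let $\rho$ be the corresponding semisimple representation of $\Pi$ over an algebraic closure $\bar K$ of $K=\F((t))$. Then $\rho\circ\gamma\cong\rho$. Let $V$ be an irreducible constituent of $\rho$. Write its multiplicity as $\ell^b\mu$ with $\mu$ prime to $\ell$.

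We first show that $V$ is a continuous representation over a finite extension of $K$. Choose a basis of $V$ and let $c:\Pi\to \bar K$ be a matrix coefficient. There is an element $a$ of the group ring $\bar K[\Pi]$ which acts as a suitable matrix unit on $V$ and as zero on the constituents not isomorphic to $V$, so that
\[
\det\bigl(1+T\rho(ga)\bigr)=(1+c(g)T)^{\ell^b\mu}\qquad\text{for all } g\in\Pi\; .
\]
The coefficients of $a$ lie in a finite extension $K'$ of $K$. Amitsur's formula \cite[Section 1]{Che} expresses the left side polynomially through the characteristic polynomials of finitely many words in $g$ and fixed elements of $\Pi$. Its coefficients are therefore continuous functions $\Pi\to K'$. The coefficient of $T^{\ell^b}$ is $\mu\,c(g)^{\ell^b}$. Hence $c$ is continuous, with values in a finite extension of $K'$.

The automorphism $\gamma^{r!}$ fixes the isomorphism class of $V$. Choose an intertwining operator $u$ with determinant one, over a finite extension $K''$ of $K$ over which $V$ is defined. The image of $\Pi$ spans a lattice in $\mathrm{End}(V)$ over the integers of $K''$, and conjugation by $u$ preserves this lattice. The adjoint representation of $\mathrm{SL}(V)$ is a finite morphism, so it is proper on $K''$-points. Thus $u$ lies in a compact group. It follows that $V$ extends to a continuous representation of $\Pi\rtimes\hat\Z$, where the generator of $\hat\Z$ acts on $\Pi$ as $\gamma^{r!}$.

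This semidirect product is a quotient of the fundamental group of the curve $X_{w_0}$ over a finite extension of $\kk(w_0)$. By Theorem~\ref{deJong} the image of $\Pi$ in $\GL(V)$ is finite. This holds for every constituent, so the coefficients of all characteristic polynomials of $\rho$ are algebraic over $\F_\ell$. They lie in $\F[[t]]$, hence in $\F$. So $\theta(R)\subset\F$, a contradiction.
\end{proof}

For us the point is that this finiteness persists, with a uniform bound, on a neighborhood of $\gamma$.

\begin{lem}\label{Open}
Let $\gamma$ be as in Lemma~\ref{Artinian}. There are an integer $D$ and an open normal subgroup $\Delta\subset\pi_1(W)$ such that the $\Z_\ell$-module $R/I_\delta$ is generated by $D$ elements whenever $\delta$ is conjugate to an element of $\gamma\Delta$.
\end{lem}

\begin{proof}
Choose $k$ with $\m^k\subset I_\gamma+\ell R$. Let $\Delta$ be the kernel of the action on $R/\m^{k+1}$, and let $D$ be the length of $R/\m^k$. For $\delta\in\gamma\Delta$ the ideals $I_\delta$ and $I_\gamma$ agree modulo $\m^{k+1}$. So $\m^k\subset I_\delta+\ell R+\m^{k+1}$, and Nakayama's lemma gives $\m^k\subset I_\delta+\ell R$. Thus $R/(I_\delta+\ell R)$ has dimension at most $D$ over $\F_\ell$. As $R/I_\delta$ is $\ell$-adically complete, it is generated by $D$ elements. Conjugate elements $\delta$ give isomorphic rings.
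\end{proof}

\subsection{Boundedness}\mbox{}\\
Call a compatible $\Ql$-system \emph{bounded} if all its eigenvalues lie in one finite extension of $\Q_\ell$. Since $\Q_\ell$ has only finitely many extensions of each degree, it is equivalent to ask that the eigenvalues have bounded degree over $\Q_\ell$.

\begin{lem}\label{Descent}
Let $X'\to X$ be an \'etale morphism of regular arithmetic schemes. A compatible $\Ql$-system on $X$ is bounded if its pullback to $X'$ is bounded.
\end{lem}

\begin{proof}
The residue degrees of $X'\to X$ are bounded. So the eigenvalues at the points of the image $U\subset X$ lie in a finite extension $E$ of $\Q_\ell$. Given $x\in|X|$, choose a test curve $C$ through $x$ and through a point of $U$. The Frobenius classes of the points of $C$ over $U$ are dense in $\pi_1(C)$. Therefore all characteristic polynomials of $\rho_C$ have coefficients in $E$, and the eigenvalues at $x$ have degree at most $r$ over $E$.
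\end{proof}

\begin{theo}\label{Bounded}
Let $f$ be a compatible $\Ql$-system of rank $r$ on a regular arithmetic scheme $X$. If all eigenvalues of $f$ reduce to $1$ in $\Fl$, then $f$ is bounded.
\end{theo}

\begin{proof}
By Proposition~\ref{Cheb} the reduction of each $\rho_C$ consists of unipotent matrices. So all monodromy groups of $f$ are pro-$\ell$ groups.

We use induction on $\dim(X)$, the case of dimension one being clear. By Proposition~\ref{ElFib} and Lemma~\ref{Descent} we may assume that there is an elementary fibration $X\to W$. By induction the eigenvalues of $f$ along the section lie in a finite extension $E$ of $\Q_\ell$.

Let $\gamma\in\pi_1(W)$ be the Frobenius at some closed point. Choose $D$ and $\Delta$ such that Lemma~\ref{Open} holds simultaneously for $\gamma,\gamma^2,\ldots,\gamma^r$. Enlarge $E$ so that it contains all extensions of $\Q_\ell$ of degree at most $D$. Call $w\in|W|$ \emph{good} if $\Frob_w$ is conjugate to an element of $\gamma^j\Delta$ for some $1\le j\le r$.\\[2mm]
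{\bf Claim.} There is a finite extension $E'$ of $E$ which contains the eigenvalues of $f$ at all closed points over all good $w$.

\begin{proof}
Let $w$ be good and write $\rho=\rho_{X_w}$. The restriction of $\rho$ to the normal subgroup $P_w$ is semisimple and factors through $\Pi$. It is invariant under conjugation by $F_w$, so the associated homomorphism $R\to\Ql$ kills $I_{\Frob_w}$. By Lemma~\ref{Open} the character of $\rho|_{P_w}$ takes values in $E$.

Write $\rho|_{P_w}=\bigoplus_i V_i\otimes M_i$, where the $V_i$ are irreducible and pairwise non-isomorphic and $P_w$ acts trivially on the $M_i$. The element $F=F_w^{r!}$ fixes the class of each $V_i$. Fix intertwining operators $u_i\in\GL(V_i)$ for $F$, and an eigenvalue $\alpha_i$ of each $u_i$. Then
\[
\rho(F)=\bigoplus_i u_i\otimes t_i\qquad\text{with } t_i\in\GL(M_i)\; .
\]
The character of $\rho$ on $P_w\rtimes F^{\Z}$ is determined by the eigenvalues of the $t_i$, of which there are at most $r$ in all. Each eigenvalue of $t_i$ has the form $\beta^{r!}/\alpha_i$, where $\beta$ is an entry of $f(s(w))$. So once $\rho|_{P_w}$ and $f(s(w))$ are given, there are at most $r^r$ possibilities for this character.

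The conjugates of $\rho$ under $\Gal(\Ql/E)$ all have isomorphic restrictions to $P_w$ and the same eigenvalues at $s(w)$. Hence the character of $\rho$ on $P_w\rtimes F^\Z$ takes values in an extension of $E$ of degree at most $r^r$. For $y\in|X_w|$ this subgroup contains all powers of $\Frob_y^{r!}$. So the eigenvalues at $y$ have degree at most $r^r\cdot r\cdot r!$ over $E$.
\end{proof}

Now let $x\in|X|$ be arbitrary. By Proposition~\ref{Approx} there is a horizontal test curve $C$ through $x$ such that $\pi_1(C)\to\pi_1(W)/\Delta$ is surjective. Let $H$ be the kernel, and let $\varphi\in\pi_1(C)$ map to the class of $\gamma$. The Frobenius classes of points with prime residue field are dense in $\pi_1(C)$. If such a class meets one of the open sets $\varphi H,\ldots,\varphi^rH$, the point lies over a good point of $W$. By the claim and by continuity, the characteristic polynomials of $\rho_C$ on these cosets have coefficients in $E'$.

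In particular this holds for the invertible matrix $\rho_C(\varphi)$. By the Cayley--Hamilton theorem we can write $1=\sum_{j=1}^r c_j\,\rho_C(\varphi)^j$ with $c_j\in E'$. For $h\in H$ we obtain
\[
\tr\,\rho_C(h)=\sum_{j=1}^r c_j\,\tr\,\rho_C(\varphi^jh)\in E'\; .
\]
Applying this to the powers of $h$, we see that the characteristic polynomial of $\rho_C(h)$ has coefficients in $E'$. The index $n=[\pi_1(W):\Delta]$ is independent of $x$, and $H$ contains all $n$-th powers. So the eigenvalues at $x$ have degree at most $rn$ over $E'$.
\end{proof}

\section{Fundamental theorems}

\noindent Let $X$ be a regular arithmetic scheme. The following three statements make up the theorem of the introduction.

\begin{theo}\label{MainCov}
A covering datum on $X$ is effective if and only if there is a $J$ such that its Galois groups on all vertical curves are $J$-Jordan.
\end{theo}

\begin{theo}\label{MainArtin}
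Taking Frobenius eigenvalues gives a bijection from the set of isomorphism classes of continuous representations $\pi_1(X)\to\GL_r(\CC)$ to the set of compatible $\CC$-systems of rank $r$ on $X$.
\end{theo}

\begin{theo}\label{MainAdic}
Let $\ell$ be invertible on $X$, and assume $\ell\ne2$ or $r\le 2$. For a compatible $\Ql$-system $f$ of rank $r$ on $X$ the following are equivalent.
\begin{enumerate}
\item[\rm (i)] There is a representation $\pi_1(X)\to\GL_r(\Ql)$ with Frobenius eigenvalues $f$.
\item[\rm (ii)] As $C$ runs through the vertical curves on $X$, the non-abelian composition factors of the monodromy groups of $f$ on $\tilde C$ have bounded order.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{MainCov}]
The Galois groups of an effective datum are subgroups of one finite group, so the condition is necessary. Conversely, assume that it holds. By Example~\ref{ExCov} and Theorem~\ref{Finiteness} there is an \'etale morphism $X'\to X$ such that the pullback of the datum is trivial at all closed points of $X'$. By Proposition~\ref{Cheb} it is trivial on all curves of $X'$ too. Finally, on a regular connected scheme a covering datum which is trivialized by an \'etale morphism is effective \cite[Proposition 3.7]{KeSch}.
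\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainArtin}]
Injectivity follows from Proposition~\ref{Cheb}. Let $f$ be a compatible $\CC$-system, and let $N(x)$ be the least common multiple of the orders of the entries of $f(x)$. A complex matrix of finite order is diagonalizable. So the kernels of the $\rho_{\tilde C}$, together with the subgroups of index $N(x)$ in the $\pi_1(x)$, form a covering datum. By Proposition~\ref{Jordan}(i) and Theorem~\ref{MainCov} it is effective. We thus obtain a finite quotient $G$ of $\pi_1(X)$ such that
\[
\ker(\rho_C)=\ker[\pi_1(C)\to G]
\]
for all test curves $C$.

Let $S\subset|X|$ be finite. Choose a test curve $C$ through $S$ such that $\pi_1(C)\to G$ is surjective. Then $\rho_C$ is a representation of $G$ with Frobenius eigenvalues $f(x)$ at all $x\in S$. Up to isomorphism $G$ has only finitely many representations of rank $r$. If each of them disagreed with $f$ at some closed point, these finitely many points would form a set $S$ contradicting what we have just seen. So one of them agrees with $f$ everywhere.
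\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainAdic}]
Each monodromy group is an extension of the finite group $G_C$ of Example~\ref{ExRes} by a pro-$\ell$ group. So the two have the same non-abelian composition factors. If (i) holds, all $G_C$ are subquotients of one finite group, which gives (ii).

Assume (ii). By Proposition~\ref{Jordan}(ii) and Remark~\ref{Closed}, the order function of Example~\ref{ExRes} is $J$-Jordan for some $J$. Theorem~\ref{Finiteness} gives an \'etale morphism $X'\to X$ such that all eigenvalues of $f$ on $X'$ reduce to $1$. By Theorem~\ref{Bounded} and Lemma~\ref{Descent}, all eigenvalues of $f$ on $X$ lie in a finite extension $E$ of $\Q_\ell$. After replacing $E$ by an extension of degree $r!$, every $\rho_C$ is defined over $E$, see \cite[Lemma 2.7]{Dr}.

Now we use Drinfeld's theorem \cite[Theorem 2.5]{Dr}. It says that $f$ comes from a lisse $E$-sheaf on the regular scheme $X$ under two conditions. First, $f$ must come from a lisse $E$-sheaf on every test curve, which we have just shown. Second, there must be a dominant \'etale morphism $X'\to X$ such that this sheaf is tame on every smooth separated curve over a finite field which maps to $X'$. Our $X'$ has this property, since the monodromy groups on its test curves are pro-$\ell$ groups.
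\end{proof}

\begin{coro}
In the situation of Theorem~\ref{MainAdic}, the system $f$ comes from a lisse $\Ql$-sheaf on $X$ in each of the following cases.
\begin{enumerate}
\item[\rm (i)] The characteristic polynomials of $f$ have coefficients in an algebraic extension of $\Q_\ell$ with finite residue field.
\item[\rm (ii)] The monodromy groups of $f$ on vertical curves are prosolvable.
\end{enumerate}
\end{coro}

\begin{proof}
Case (ii) is immediate. In case (i) let $\F$ be the residue field. A semisimple representation over $\Fl$ whose characteristic polynomials lie in $\F[T]$ is defined over $\F$. So all the groups $G_C$ embed into $\GL_r(\F)$.
\end{proof}

\section{Comparison with the abelian and the geometric case}

\noindent We first explain how Wiesend's finiteness theorem is contained in Theorem~\ref{Finiteness}. Let $C(X)$ be Wiesend's class group \cite[Section 4]{Kerz}, let $U\subset C(X)$ be an open subgroup, and let $N(x)$ be the order of the class of $x$ in $C(X)/U$.

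For a horizontal curve the image of its class group in $C(X)/U$ is finite. So all $N(x)$ are finite. For a vertical curve this image is a finitely generated abelian group, and it is generated by classes of closed points. Hence it is finite as well. By one-dimensional class field theory $N$ is therefore an order function with $e=J=1$. Theorem~\ref{Finiteness} shows that $N$ is bounded on a dense open subscheme. The closed points of this subscheme generate $C(X)/U$, so this group has finite exponent. It is then finite by the weak existence theorem of \cite[Section 7]{Kerz}.

The argument also gives a bound. Suppose that $X\to W$ is an elementary fibration and that $U$ contains the classes of the points of the section. Then $d=m=1$ in Section~4. So the exponent of $C(X)/U$ divides
\[
\#\mathcal J_{w_1}(\kk(w_1))\cdot\#\mathcal J_{w_2}(\kk(w_2))\; ,
\]
where $\mathcal J_{w_1}$ and $\mathcal J_{w_2}$ are the generalized Jacobians of any two closed fibres of different characteristics.

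For varieties over a finite field the analog of Theorem~\ref{MainArtin} fails already in rank one. This is shown by the classical diagonal construction of pseudo-polynomials.

\begin{example}
Enumerate the irreducible polynomials $g_1,g_2,\ldots$ in $\F_p[u,v]$. We choose inductively integers $k_1<k_2<\cdots$, closed points $x_n$ of $\mathbb A^2_{\F_p}$, and multiples $h_n$ of $g_1\cdots g_{k_n}$. Given $k_n$, take a point $x_n$ at which $g_1\cdots g_{k_n}$ does not vanish. Take $h_n$ such that $h_n(x_n)$ has non-zero trace to $\F_p$. Then take $k_{n+1}>k_n$ so large that $g_1\cdots g_{k_{n+1}}$ vanishes at $x_n$.

For any sequence $(c_n)$ in $\F_p$ the series $\sum_n c_nh_n$ restricts to a finite sum on every curve. Fix a non-trivial character $\psi:\F_p\to\CC^\times$. By Artin--Schreier theory
\[
x\longmapsto \psi\Bigl(\mathrm{Tr}_{\kk(x)/\F_p}\sum_n c_nh_n(x)\Bigr)
\]
comes from a character on each curve. If two sequences first differ in the $n$-th place, the two functions differ at $x_n$. So we obtain uncountably many compatible systems, while $\pi_1(\mathbb A^2_{\F_p})$ has only countably many continuous complex characters.
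\end{example}

In positive characteristic one therefore has to bound the ramification, as in the theorem of Kerz and Saito \cite{KeSa}. Theorem~\ref{MainArtin} says that for Artin representations on a scheme flat over $\Z$ no such bound is needed in any rank.

\end{document}
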